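# The structure of reduced free products and graph products of operator algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the ideal structure of reduced free products, and of irreducible graph products, of arbitrary unital C\*-algebras with faithful states. Apart from the classical case of two projections, the product is an extension of an explicit finite-dimensional algebra by a simple ideal. This gives a necessary and sufficient numerical criterion for simplicity. The ideal is purely infinite in the nontracial case, and the product has stable rank one in the tracial case. Whenever the product is simple, it is selfless. For von Neumann algebras we show that the diffuse part of the product is a full factor and we compute its type. This solves the type classification problem posed by Charlesworth and Jekel.

## 1. Introduction

Let $\Gamma$ be a finite simple graph with vertex set $V$. For each $v\in V$ let $A_v\neq\mathbb C$ be a unital C\*-algebra with a faithful state $\varphi_v$. Let $(A,\varphi)$ be the reduced graph product [CF]. Algebras at adjacent vertices commute, and a graph with no edges gives the reduced free product.

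**Standing assumptions.** We assume that $|V|\ge2$ and that the complement of $\Gamma$ is connected. If $|V|=2$, we assume that one of the two algebras has dimension at least $3$.

Little is lost by this. A general graph product is the spatial tensor product of the graph products over the components of the complement. A one-vertex component contributes $A_v$ itself, and the other excluded case is the well-known algebra of two free projections.

### Results

Let $\pi:A_v\to M_n$ be an irreducible representation. It corresponds to a summand $M_n$ of $A_v^{**}$, on which $\varphi_v=\operatorname{Tr}(D\,\cdot)$ for some $D\geq 0$. Define the *weight*
$$w(\pi)=1/\operatorname{Tr}(D^{-1})\in[0,1),$$
with $w(\pi)=0$ if $D$ is singular. For a character, this is the mass of the corresponding atom. For $U\subseteq V$ put
$$\mathfrak K_U(x)=\sum_{K\subseteq U\text{ clique}}(-1)^{|K|}\prod_{v\in K}x_v ,$$
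where the empty clique contributes $1$. Call a family $(\pi_v)_{v\in V}$ of finite-dimensional irreducible representations *admissible* if
$$\mathfrak K_U\big((1-w(\pi_v))_v\big)\ge0\quad\text{for all }U\subseteq V .$$

Let $A_0$ be the closed ideal of $A$ generated by the commutators $[a,b]$ with $a\in A_s$, $b\in A_t$ and $s\ne t$.

**Theorem A.** *The ideal $A_0$ is nonzero and simple. The quotient $A/A_0$ is finite-dimensional, and its irreducible representations are exactly the $\bigotimes_v\pi_v$ with $(\pi_v)$ admissible. In particular, $A$ is simple if and only if there is no admissible family.*

Thus every ideal of $A$ either contains $A_0$ or is a finite-dimensional direct summand. For free products the criterion reads as follows.

**Corollary.** *Let $w_v$ be the largest weight of a finite-dimensional irreducible representation of $A_v$, with $w_v=0$ if there is none. The reduced free product is simple if and only if $\sum_v(1-w_v)>1$. For two algebras, the condition is $w_1+w_2<1$.*

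Following Robert [Ro, Theorem 2.6], a pair $(B,\rho)$ with $B\neq\mathbb C$ is *selfless* if the diagonal embedding into some ultrapower $(B^{\mathcal U},\rho^{\mathcal U})$ extends to a state-preserving embedding of a reduced free product $(B,\rho)*(C,\kappa)$ with $C\ne\mathbb C$. When $\rho$ is a trace, this implies stable rank one and strict comparison [Ro, Theorem 3.1].

**Theorem B.**

1. *If some $\varphi_v$ is not a trace, then $A_0$ is purely infinite.*
2. *If all $\varphi_v$ are traces, then $A_0$ has a unique tracial state and $A$ has stable rank one.*
3. *$(A,\varphi)$ is selfless whenever $A$ is simple.*

**Theorem C.** *Let $(M_v,\varphi_v)$ be von Neumann algebras with separable preduals and faithful normal states, satisfying the standing assumptions. Their von Neumann graph product is $M=M_d\oplus M_c$, where $M_d$ is finite-dimensional (possibly zero) and $M_c$ is a full diffuse factor. Connes' invariant is*
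$$T(M_c)=\{r\in\mathbb R:\ \sigma_r^{\varphi_v}=\mathrm{id}\text{ for all }v\}.$$
*Hence $M_c$ is of type $\mathrm{II}_1$ if all $\varphi_v$ are traces, of type $\mathrm{III}_\lambda$ if this group is $\frac{2\pi}{\log\lambda}\mathbb Z$ with $0<\lambda<1$, and of type $\mathrm{III}_1$ otherwise.*

The summand $M_d$ is computed in [CJ], so Theorem C completes the type decomposition.

### Previous results

For free products, Theorem C is Ueda's theorem [Ue, Theorem 4.1]. For graph products, factoriality and fullness were known when every vertex algebra has a state-zero unitary in its centralizer [C+]. The center was known when all vertex algebras are two-dimensional, that is, for right-angled Hecke algebras [Ga, RS]. Charlesworth and Jekel [CJ] found the type I factor summands in general and left the diffuse part open.

To my knowledge, Theorems A and B are new already for free products of two algebras. The earlier results are these.

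- Simplicity [Av], stable rank one [DHR] and pure infiniteness [DR, Dy3] of free products were known under additional hypotheses, typically the existence of state-zero unitaries.
- Sharp simplicity criteria were known for finite-dimensional commutative algebras and related cases [Dy2], for finite-dimensional algebras with traces [Iv], and for right-angled Hecke algebras [K1].
- Klisse [K2] gave simplicity criteria for graph products under a growth condition on suitable centered elements.
- Selflessness was known under hypotheses involving rapid decay, state-zero unitaries or Haar unitaries [HKR, FKOP, GKPT, KP]. Klisse and Pagliero [KP] showed that it is equivalent to simplicity for the Hecke algebras of $(\mathbb Z/2)^{*n}$.

### Method

We need no state-zero unitaries. Let $e_v$ be the projection onto the words of the Fock space that cannot begin at $v$. We show that a noncompact ideal contains elements that are bounded below on the range of $e_v$. On the other hand, if two vertex algebras fail to commute modulo an ideal, a determinant argument for two projections produces a state that vanishes on the ideal and is supported under some $e_v$. Together these facts give simplicity of $A_0$. Theorems B and C come from a form of Powers averaging with non-unitary words.

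The projections $e_v$ are also used in [K2], and Proposition 3.1 is close in spirit to the maximal ideal theorem there. Dihedral subalgebras were used for Hecke algebras in [Ga]. Section 4 adapts an induction of Shearer [Sh], and Section 6 uses Ozawa's method [Oz] of producing free semicircular elements from isometries.

## 2. Words

Inner products are linear in the first variable. Let $(H_v,\Omega_v)$ be the GNS space of $\varphi_v$ and put $H_v^\circ=\Omega_v^\perp$. The algebra $A$ acts on the graph product Fock space $H$, with vacuum vector $\Omega$ [CF]. Write $\mathbb K$ for the compact operators on $H$.

Call two vertices *free* if they are distinct and not adjacent. A *word* is an elementary tensor $\xi_1\cdots\xi_n$ with letters $\xi_i\in H_{v_i}^\circ$, where $v_1\cdots v_n$ is reduced. Reduced means that between any two occurrences of a vertex there is a vertex free from it. Words that differ by swapping consecutive letters at adjacent vertices are identified. The words, including the empty word $\Omega$, span a dense subspace of $H$.

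Say that $\xi_i$ *precedes* $\xi_j$ if $i<j$ and $v_i,v_j$ are equal or free, and extend this relation by transitivity. The rearrangements of a word are the linear extensions of this partial order. Minimal letters are called *initial* and maximal letters *final*. A concatenation $\zeta\eta$ is reduced exactly when no vertex carries both a final letter of $\zeta$ and an initial letter of $\eta$.

An element of $A_v$ acts on a word by scaling it, or by creating, changing or deleting an initial letter at $v$. Let $Q_v$ be the projection onto the words with an initial letter at $v$, and put $e_v=1-Q_v$. These projections commute, and
$$e_vae_v=\varphi(a)e_v\ \ (a\in A_v),\qquad Q_sQ_t=0\ \ (s,t\text{ free}),\qquad [e_s,A_t]=0\ \ (s,t\text{ adjacent}).\tag{1}$$
By weak\* continuity, (1) also holds for the algebras $A_v^{**}\subseteq B(H)^{**}$.

Let $H^v$ be the closed span of the words with a final letter at $v$. Let $\mathcal A$ be the \*-algebra generated by the $A_v$. An element of $\mathcal A$ has *degree at most $m$* if it is a linear combination of products of at most $m$ elements of $\bigcup_v A_v$.

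**Lemma 2.1.** *The state $\varphi$ is faithful on $A$. The ideal $A\cap\mathbb K$ is generated by finite-rank central projections of $A$.*

*Proof.* For faithfulness we follow [Dy1]. Fix $v$ and write $H=H'\otimes H_v$, where $H'=(H^v)^\perp$. The algebras $A_u$ with $u\ne v$ act on the first factor. An element of $A_v$ acts on the second factor if the word in $H'$ uses only neighbours of $v$, and on the first factor otherwise. Hence $A\subseteq B(H')\otimes_{\min}A_v$.

Suppose $a\ge0$ and $a\zeta=0$ with $\zeta\in H'$. The slice of $a$ by $\zeta$ is a positive element of $A_v$ killed by $\varphi_v$, so it is zero. Thus $a$ vanishes on $\zeta\otimes H_v$. By induction on word length, $a\Omega=0$ implies $a=0$.

The algebra $A\cap\mathbb K$ is a direct sum of elementary algebras, each acting with finite multiplicity. The restriction of a vector state to such a summand has a density of finite rank. By faithfulness, each summand is therefore finite-dimensional. It is an ideal of $A$, so its unit is central. ∎

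### Persistent letters

Let $x\in\mathcal A$ be a linear combination of products of at most $m$ elements of a finite set $F\subseteq\bigcup_v A_v$. Put
$$E_v=\operatorname{span}\{a_1^*\cdots a_j^*\Omega_v:\ 0\le j\le m,\ a_i\in F\cap A_v\}.$$
Call a letter at $v$ in a word *persistent* if it is orthogonal to $E_v$, or if at least $m$ letters precede it.

When the action of $x$ is expanded, a persistent letter is never deleted. In the first case the coefficient of deletion is always zero. In the second case there are too few steps to reach the letter. The letters that come after a persistent letter never become initial, so they are untouched. This gives two facts.

**(P1)** Suppose that $\zeta$ has a final letter at $v$ which is persistent or is preceded by a persistent letter. Suppose that $\eta$ has exactly one initial letter, at a vertex free from $v$. Then $x\zeta\in H^v$ and $x(\zeta\eta)=(x\zeta)\eta$.

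**(P2)** $H$ has an orthonormal basis of words, all but finitely many of which contain a persistent letter.

For (P2), take the letters from orthonormal bases of the $H_v^\circ$ adapted to $E_v\ominus\mathbb C\Omega_v$. A basis word with no persistent letter uses each vertex at most $m$ times, and its letters lie in a fixed finite set.

### Chains and blocks

A *chain from $s$ to $t$* is a product $u=a_1\cdots a_n$ of centered elements $a_i\in A_{v_i}$, where $v_1=s$, $v_n=t$, and consecutive vertices are free. We also write $u$ for the word $u\Omega$, which has only one arrangement. Put $\ell(u)=ue_t$. This operator sends $\eta\in e_tH$ to the concatenation $u\eta$, so
$$\ell(u)=Q_s\ell(u),\qquad \ell(u)^*\ell(u)=\|u\Omega\|^2e_t .$$
If $uu'$ is a chain, then $\ell(uu')=\ell(u)\ell(u')$.

If the $a_i$ are self-adjoint with $\varphi(a_i^2)=1$, then
$$\|u\|\le\textstyle\sum_i\|a_i\|.\tag{2}$$
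Indeed, $u=a_1u'=\ell(a_1)u'+a_1Q_s\ell(u'^*)^*$, and (2) follows by induction.

We will use the following observation.

**(R)** If $u'u''$ is a chain and $u''$ visits every vertex, then every rearrangement of a word $u'u''\eta$ begins with $u'$, followed by the first letter of $u''$. Here $u'$ may be empty.

This holds because each letter of $\eta$ is preceded by a letter of $u''$ at the same vertex.

For each $v$, choose a centered self-adjoint $b_v\in A_v$ with $\varphi(b_v^2)=1$. If $|V|=2$, choose a second such element $b_v'$ with $\varphi(b_vb_v')=0$, at a vertex where $\dim A_v\ge3$. For commutative $A_v$ this is possible by Gram–Schmidt. Otherwise the centered self-adjoint elements form a real space of dimension at least $3$, and we impose two real linear conditions.

Given free vertices $s,t$, choose two chains from $s$ to $t$ in these letters, of the form
$$y_0=u\beta_0u',\qquad y_1=u\beta_1u',$$
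where $\beta_0\neq\beta_1$ are letters and each of $u,u'$ visits every vertex. If $|V|\ge3$, let $u$ end and $u'$ begin at a vertex that is free from two different vertices, and put $\beta_0,\beta_1$ at those two vertices. If $|V|=2$, use $b_v$ and $b_v'$.

We call $(y_0,y_1)$ a *pair of blocks* and write $d$ for their common length. Note that $(y_0^*,y_1^*)$ is a pair of blocks from $t$ to $s$. For a binary string $\mu=\mu_1\cdots\mu_n$, put $y_\mu=y_{\mu_1}\cdots y_{\mu_n}$. By (R), for $|\mu|=|\nu|\geq1$,
$$\ell(y_\mu)^*\ell(y_\nu)=\delta_{\mu\nu}e_t,\qquad \ell(y_\mu^*)^*\ell(y_\nu^*)=\delta_{\mu\nu}e_s.\tag{3}$$
Finally, define the *marker* $W_n=y_0^ny_1y_0$.

**Lemma 2.2.** *Let $\zeta,\zeta'\in H^t$ be words whose lengths differ by at most $n$, and let $\eta,\eta'\in e_tH$. Then*
$$\langle\zeta W_n\eta,\zeta'W_n\eta'\rangle=\langle\zeta,\zeta'\rangle\langle\eta,\eta'\rangle.$$

*Proof.* Extend the chosen letters to orthonormal bases of the $H_v^\circ$. It suffices to treat basis words. Suppose that $\zeta W_n\eta=\zeta'W_n\eta'$, with $k=|\zeta'|-|\zeta|\in[0,n]$.

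By (R), the letters outside $\zeta$ are the first letter of the displayed copy of $W_n$ together with all letters that it precedes. The same holds for $\zeta'$. These two first letters lie at the same vertex, so they are comparable. Hence $\zeta'=\zeta\gamma$ and $W_n\eta=\gamma W_n\eta'$ for a word $\gamma$ of length $k$.

If $k>0$, then (R) shows that the string $y_0^ny_1$ has period $k$. It then has period $kd\le nd$, which forces $y_1=y_0$. So $k=0$, $\zeta=\zeta'$ and $\eta=\eta'$. ∎

**Lemma 2.3.** *Let $a$ have degree at most $m$, where $m\geq1$. Let $\mu=\mu'\mu''$ and $\nu=\nu'\nu''$ be strings of equal length with $|\mu'|=|\nu'|=m$. Then*
$$\ell(y_\mu W_m)^*\,a\,\ell(y_\nu W_m)=\varphi(y_\mu^*ay_\nu)e_t,\qquad \varphi(y_\mu^*ay_\nu)=\delta_{\mu''\nu''}\,\varphi(y_{\mu'}^*ay_{\nu'}).$$

*Proof.* The last letters of $y_\nu$ and $y_{\nu'}$ are persistent. By (P1), $a(y_\nu W_m\eta)=(ay_\nu\Omega)W_m\eta$. Since $a$ changes lengths by at most $m$, Lemma 2.2 gives the first formula. The second holds because $ay_\nu\Omega=(ay_{\nu'}\Omega)y_{\nu''}$ and $y_\mu$ has only one arrangement. ∎

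## 3. Simplicity of $A_0$

**Proposition 3.1.** *If $a\in A$ is not compact and $r\in V$, there is $c\in A$ with $e_rc^*a^*ac\,e_r\ge e_r$.*

*Proof.* Let the essential norm of $a$ be $4|V|\varepsilon$, and choose $x\in\mathcal A$ with $\|a-x\|<\varepsilon$. In the basis from (P2), discard the finitely many words with no persistent letter. Assign to each remaining word a vertex $v$ for which it satisfies the hypothesis of (P1).

This splits a subspace of finite codimension into $|V|$ orthogonal pieces. On the piece belonging to some $v$, the operator $x$ has norm greater than $3\varepsilon$. Choose a unit vector $\zeta$ in that piece, a finite sum of words, with $\|x\zeta\|>3\varepsilon$.

Using the chosen letters, take a chain $u$ from a vertex free from $v$ to $t$, and a chain $u'$ from $s$ to $r$. Put $g=uW_nu'$, where $n$ exceeds all word lengths occurring in $\zeta$ and $x\zeta$. For $\eta\in e_rH$, (P1) and Lemma 2.2 give
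$$\|\zeta g\eta\|=\|\eta\|,\qquad \|x(\zeta g\eta)\|=\|(x\zeta)g\eta\|\ge3\varepsilon\|\eta\|.$$
So $\|a(\zeta g\eta)\|\ge2\varepsilon\|\eta\|$.

Choose a linear combination $c_0$ of products of centered elements, with the same vertex sequences as the words of $\zeta$, such that $\|a\|\,\|c_0\Omega-\zeta\|<\varepsilon$. Then $c_0g\eta=(c_0\Omega)g\eta$. By Lemma 2.2 again, $\|ac_0g\eta\|\ge\varepsilon\|\eta\|$. Take $c=c_0g/\varepsilon$. ∎

**Proposition 3.2.** *A closed ideal $I$ of $A$ with $I\not\subseteq\mathbb K$ contains $A_0$.*

*Proof.* Suppose not. Then $[A_s,A_t]\not\subseteq I$ for some free vertices $s,t$. Write $I^{**}=(1-c)A^{**}$, where $c$ is a central projection of $A^{**}$.

*Step 1: two projections.* There are self-adjoint elements of $A_s$ and $A_t$ whose commutator is not killed by $c$. They have spectral projections $p\in A_s^{**}$ and $q\in A_t^{**}$ with $[p,q]c\ne0$. We can take these for half-lines whose endpoints lie strictly between the extremes of the respective spectra. By faithfulness, $0<\varphi(p),\varphi(q)<1$.

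Let $D=C^*(1,p,q)$. The algebra $Dc$ is noncommutative and is generated by two projections and its unit. So it has a two-dimensional irreducible representation. Extend a vector state of this representation to a state of $B(H)^{**}$ with value $1$ at $c$, and let $\mathcal H$ be the GNS space of the extension. Then $c\mathcal H$ contains a two-dimensional irreducible $D$-invariant subspace $X$.

The ideal $I$ kills $c\mathcal H$. Proposition 3.1 therefore gives
$$c\mathcal H\cap e_r\mathcal H=0\qquad\text{for every }r\in V.\tag{4}$$
We will contradict (4).

*Step 2: locating $X$.* Put
$$b=\frac{p-\varphi(p)}{\sqrt{\varphi(p)(1-\varphi(p))}},\qquad b'=\frac{q-\varphi(q)}{\sqrt{\varphi(q)(1-\varphi(q))}},\qquad \ell=be_s,\qquad \ell'=b'e_t .$$
By (1), $\ell$ maps $e_s\mathcal H$ isometrically into $Q_s\mathcal H\subseteq e_t\mathcal H$. The symmetric statement holds for $\ell'$. Define
$$K_s=\bigcap_n(\ell\ell')^n\mathcal H\subseteq Q_s\mathcal H,\qquad K_t=\bigcap_n(\ell'\ell)^n\mathcal H\subseteq Q_t\mathcal H,\qquad K=K_s\oplus K_t .$$
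Then $bK_t=K_s$ and $b'K_s=K_t$. Since $b^2\in\operatorname{span}(1,b)$ and $b'^2\in\operatorname{span}(1,b')$, the subspace $K$ reduces $D$. We claim that $X\subseteq K$.

On $X$, both $b$ and $b'$ have determinant $-1$. So $bb'$ has an eigenvector $\xi\in X$ whose eigenvalue satisfies $|\lambda|\ge1$. Let $\xi'$ be the component of $\xi$ in $K^\perp$. Then $bb'\xi'=\lambda\xi'$. Since $Q_t\le e_s$ and $(b'b)^ne_s=(\ell'\ell)^n$, we have
$$Q_t\xi'=\lambda^{-n}Q_t(bb')^n\xi'=\lambda^{-n}Q_t\big((\ell'\ell)^n\big)^*\xi' .$$
The right side tends to $0$, because $\xi'\perp K_t$. Hence $\xi'=e_t\xi'$, and so $\lambda\xi'=\ell\ell'\xi'$. This puts $\xi'$ in $K_s$, so $\xi'=0$. Thus $\xi\in K$ and $X=D\xi\subseteq K$.

*Step 3: the case $|V|\ge3$.* Some vertex $r\notin\{s,t\}$ is free from $s$ or from $t$, say from $s$. Then $Q_rK_s=0$. If $r$ is free from $t$, then also $Q_rK_t=0$. If $r$ is adjacent to $t$, then $Q_rK_t=b'Q_rK_s=0$. So $X\subseteq e_r\mathcal H$, contradicting (4).

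*Step 4: the case $|V|=2$.* Say $\dim A_s\ge3$. Choose $0\neq a\in A_s$ with $\varphi(ap)=\varphi(a(1-p))=0$. One of $ap\Omega_s$ and $a(1-p)\Omega_s$ is nonzero. Let $p_0\in\{p,1-p\}$ satisfy $ap_0\Omega_s\neq0$.

Take $0\ne\xi\in p_0X$. Since $K=K_t+bK_t$, we have $\xi=p_0\eta$ for some $\eta\in K_t\subseteq e_s\mathcal H$. By (1),
$$\|a\xi\|^2=\varphi(p_0a^*ap_0)\|\eta\|^2>0,\qquad e_sa\xi=\varphi(ap_0)\eta=0 .$$
So $a\xi$ is a nonzero vector in $c\mathcal H\cap Q_s\mathcal H\subseteq c\mathcal H\cap e_t\mathcal H$, contradicting (4). ∎

We can now prove the first assertion of Theorem A. The ideal $A_0$ is nonzero, because $[b_s,b_t]\Omega\ne0$ for free $s,t$. If $z\in A$ is a finite-rank central projection, then $A(1-z)\not\subseteq\mathbb K$, so $A_0z=0$ by Proposition 3.2. Lemma 2.1 gives
$$A_0\cap\mathbb K=0.\tag{5}$$
A nonzero ideal of $A_0$ is therefore a noncompact ideal of $A$, and it equals $A_0$ by Proposition 3.2. Hence $A_0$ is simple.

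## 4. The quotient

Let $\pi$ be an irreducible representation of $A$ that kills $A_0$. The algebras $\pi(A_v)''$ commute with each other, so each is a factor. By Arveson's theorem, extend $\pi$ to a unital completely positive map $\Theta$ on $B(H)$. Extend $\pi$ and $\Theta$ normally to the biduals. Then $\Theta$ is an $A^{**}$-bimodule map.

**Finite dimensionality.** Let $s,t$ be free. Let $p\in A_s^{**}$ and $q\in A_t^{**}$ be projections with nonzero images under $\pi$. These images lie in commuting factors, so they have a common fixed unit vector $\xi$. We have $e_s+e_t\ge1$, $\|pe_sp\|=\varphi(p)$ and $\|qe_tq\|=\varphi(q)$. Therefore
$$1\le\langle\Theta(e_s+e_t)\xi,\xi\rangle\le\varphi(p)+\varphi(q).$$

Fix a projection $q_0\in A_t^{**}$ with $0<\varphi(q_0)<1$. We may take $q=q_0$ or $q=1-q_0$. Hence there is $\delta>0$, independent of $\pi$, such that $\pi(p)\ne0$ implies $\varphi(p)\ge\delta$.

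It follows that $\pi(A_s)''$ is a matrix algebra, and that $\varphi_s$ has an invertible density $D_s\geq\delta$ on the corresponding summand of $A_s^{**}$. Only finitely many such summands exist. So $\pi=\bigotimes_v\pi_v$ with each $\pi_v$ finite-dimensional and irreducible, and there are finitely many possibilities for $\pi$. Thus $A/A_0$ is finite-dimensional.

**The family $(\pi_v)$ is admissible.** Put $x_v=1-w(\pi_v)>0$. Define states $\rho_v=w(\pi_v)\operatorname{Tr}(D_v^{-1}\,\cdot)$ and $\omega=(\bigotimes_v\rho_v)\circ\Theta$.

Fix $v$, and choose matrix units $f_{ij}$ for the summand of $A_v^{**}$ with $\varphi(f_{ij})=\delta_{ij}t_j$. By (1), the elements $t_j^{-1/2}f_{ij}e_v$ are partial isometries with orthogonal ranges. If $E$ is a product of projections $e_u$ with $u$ adjacent to $v$, it follows that
$$\sum_{i,j}t_j^{-1}f_{ij}\,e_vE\,f_{ji}\le E .$$
On the matrix algebra, the map $Y\mapsto\sum t_j^{-1}f_{ij}Yf_{ji}$ equals $w(\pi_v)^{-1}\rho_v(\cdot)1$. Applying $\omega$ gives $\omega(e_vE)\le w(\pi_v)\,\omega(E)$. Equivalently, $\omega(Q_vE)\ge x_v\,\omega(E)$.

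Let $P(U)=\omega(\prod_{u\in U}e_u)\geq 0$, and let $N(v)$ be the set of neighbours of $v$. Since $Q_ve_u=Q_v$ when $u,v$ are free, for $v\notin U$ we get
$$P(U\cup\{v\})\le P(U)-x_vP(U\cap N(v)),\qquad \mathfrak K_{U\cup\{v\}}=\mathfrak K_U-x_v\mathfrak K_{U\cap N(v)}.\tag{6}$$
Here the polynomials are evaluated at $x$.

First, $P(U)>0$ for all $U\ne V$. A minimal counterexample $U$ would be nonempty. By connectedness, some $v\notin U$ is free from a vertex of $U$. Then (6) gives $P(U\cap N(v))=0$, contradicting minimality.

Next we show, by induction on size, that $\mathfrak K_U>0$ for $U\ne V$, and that the ratio $R(U)=P(U)/\mathfrak K_U$ does not increase as such a set $U$ grows. By the induction hypothesis $R(U\cap N(v))\ge R(U)>0$, so (6) gives
$$P(U\cup\{v\})\le R(U)\,\mathfrak K_{U\cup\{v\}}.$$
This proves the inductive step when $U\cup\{v\}\ne V$. When $U\cup\{v\}=V$, it gives $\mathfrak K_V\ge0$.

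**Every admissible family occurs.** Let $(\pi_v)$ be admissible and $x_v=1-w(\pi_v)$. For free $s,t$ we have $x_s+x_t\le1$, so $0<x_v<1$ for all $v$. Put $q_v=x_v/(1-x_v)=\operatorname{Tr}(D_v^{-1})-1$.

With matrix units as above, the map $a\Omega_v\otimes\xi\mapsto\pi_v(a)\xi$ has adjoint
$$\xi\mapsto\sum_{i,j} t_j^{-1}f_{ij}\Omega_v\otimes \pi_v(f_{ji})\xi .$$
This vector has squared norm $(1+q_v)\|\xi\|^2$, and its component along $\Omega_v$ is $\Omega_v\otimes\xi$. So the restriction of the map to $H_v^\circ\otimes\mathbb C^{n}$ has norm $q_v^{1/2}$.

Regard $\pi=\bigotimes_v\pi_v$ as a representation of the universal \*-algebra generated by the $A_v$ with the commutation relations of $\Gamma$. Decompose an element $a$ of degree at most $n$ according to reduced vertex sequences. Composing the maps above and using Cauchy–Schwarz gives
$$\|\pi(a)\|\le Z_n^{1/2}\|a\Omega\|,\qquad Z_n=\sum_{k\le n}\ \sum_{v_1\cdots v_k}q_{v_1}\cdots q_{v_k}.\tag{7}$$
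The inner sum is over reduced sequences up to rearrangement.

By [CJ, Lemma 4.1], the corresponding infinite series with weights $x'_v/(1-x'_v)$ converges whenever $x'\in[0,1)^V$ and all $\mathfrak K_U(x')>0$. This condition holds if $0\le x_v'<x_v$ for all $v$. Indeed, $\mathfrak K_U$ is affine in each variable, so $\mathfrak K_U(x')$ is a convex combination of the numbers $\mathfrak K_{U'}(x)\geq0$ for $U'\subseteq U$, with positive weight on $\mathfrak K_\emptyset=1$.

So the series converges with weights $\theta q_v$ for every $0<\theta<1$, and hence $Z_n^{1/n}\to1$. Apply (7) to $(a^*a)^j$ and take $2j$-th roots. This gives $\|\pi(a)\|\le\|a\|_{B(H)}$. So $\pi$ is a representation of $A$, and it clearly kills $A_0$. This completes the proof of Theorem A. ∎

The Corollary follows because $\mathfrak K_U(x)=1-\sum_{v\in U}x_v$ when there are no edges. The largest weight exists because the weights at a vertex sum to at most $1$.

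## 5. Averaging

Fix a pair of blocks from $s$ to $t$. Define completely positive maps on $B(H)$ by
$$\Phi(x)=\tfrac12\sum_i y_ixy_i^*,\qquad \Phi'(x)=\tfrac12\sum_i y_i^*xy_i ,$$
and put $h_n=\Phi^n(1)$. Below, $C$ denotes a constant depending only on the blocks.

**Lemma 5.1.**

(a) *$\|\Phi^n(Q_s)\|\le2^{-n}$, and $\|\Phi^n(x-e_sxe_s)\|\le C2^{-n/2}\|x\|$ for all $x\in B(H)$.*

(b) *There is a positive $h\in A_0$ with $\|h_n-h\|\le C2^{-n/2}$ and $e_she_s=e_s$. The analogous statements hold for $\Phi'$, with $t$ in place of $s$ and with a limit $h'$.*

(c) *The limits $\psi=\lim\varphi\circ\Phi'^{\,n}$ and $\psi'=\lim\varphi\circ\Phi^n$ exist pointwise and are states on $A$. For $a\in A$, we have $\Phi'^{\,n}(a)\to\psi(a)h'$ and $\Phi^n(a)\to\psi'(a)h$ in norm.*

*Proof.* By (3), $e_sh_ne_s=e_s$ and $\Phi^n(Q_s)\le\Phi^n(e_t)\le2^{-n}$. Write $x-e_sxe_s=Q_sx+e_sxQ_s$. Cauchy–Schwarz gives
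$$\|\Phi^n(x-e_sxe_s)\|\le2^{1-n/2}\|h_n\|^{1/2}\|x\|.$$
Take $x=h_1-1$. Then $\|h_{n+1}-h_n\|\le C2^{-n/2}\|h_n\|^{1/2}$. Since $\|h_n\|\ge1$, we get $\|h_{n+1}\|\le(1+C2^{-n/2})\|h_n\|$. So $\|\Phi^n\|=\|h_n\|$ is bounded. This proves (a), and also (b) except for the claim $h\in A_0$.

By (5) and Proposition 3.1, there is a positive $a\in A_0$ with $e_sae_s\ge e_s$. By (a), $\Phi^n(a)\ge h-\varepsilon_n1$ with $\varepsilon_n\to0$. So the image of $h$ in $A/A_0$ is zero.

For (c), symmetry and density reduce us to $\Phi'$ and to an element $a$ of degree at most $m$. By Lemma 2.3, $\varphi(\Phi'^{\,n}(a))$ is constant for $n\ge m$. Each $\varphi\circ\Phi'^{\,n}$ is a state, so $\psi$ is a state.

Suppose that $\mu$ contains the substring $0^m10$ somewhere after its first $m$ digits. Then Lemma 2.3 gives $\ell(y_\mu)^*a\,\ell(y_\mu)=\varphi(y_\mu^*ay_\mu)e_t$. The proportion of such strings among those of length $N$ tends to $1$. For the other strings, both sides have norm at most $\|a\|$. Hence $e_t\Phi'^{\,N}(a)e_t\to\psi(a)e_t$ as $N\to\infty$. Now apply $\Phi'^{\,n}$ and use (a) and (b). ∎

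The next lemma produces elements of $A$ that are approximately a creation operator plus an annihilation operator. Fix $m\geq1$. For a chain $g$ from $s$ to $s$, put $\tilde g=W_mgW_m^*$. Let $\bar\mu$ be the reverse of the string $\mu$, and define
$$X_n(g)=2^{-n/2}\sum_{|\mu|=n}y_\mu\,\tilde g\,y_{\bar\mu}^*\in A,\qquad T_n(g)=2^{-n/2}\sum_{|\mu|=n}y_\mu\,\tilde g\,e_s\,y_{\bar\mu}^*\in B(H).$$

**Lemma 5.2.** *We have $\|T_n(g)\|\le C\|g\Omega\|$. As $n\to\infty$,*
$$\|X_n(g)-T_n(g)-T_n(g^*)^*\|\to0 .$$
*If $\ell(g)^*\ell(g')=\lambda e_s$ and $a$ has degree at most $m$, then $T_n(g)^*aT_n(g')\to\lambda\psi(a)h$ in norm.*

*Proof.* By (3), $T_n(g)^*T_n(g)=\|g\Omega\|^2\Phi^n(e_s)$, which gives the bound.

Since $e_s\tilde ge_s=0$, we have $\tilde g=\tilde ge_s+e_s\tilde g+Q_s\tilde gQ_s$. The first two terms contribute $T_n(g)$ and $T_n(g^*)^*$. The third contributes
$$2^{-n/2}\sum_\mu\ell(y_\mu)\,Q_s\tilde gQ_s\,\ell(y_{\bar\mu})^*,$$
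which has norm at most $2^{-n/2}\|\tilde g\|$ by (3).

Finally, Lemma 2.3 gives $T_n(g)^*aT_n(g')=\lambda\,\Phi^{n-m}(x)$ for $n\geq m$, where
$$x=2^{-m}\sum_{|\mu|=|\nu|=m}\varphi(y_\mu^*ay_\nu)\,y_{\bar\mu}e_sy_{\bar\nu}^* .$$
By (3), $e_sxe_s=\psi(a)e_s$. Now apply Lemma 5.1. ∎

The bound on $\|T_n(g)\|$ does not depend on $m$. So the last assertion holds to any prescribed accuracy for any finite set of elements $a\in A$, by taking first $m$ and then $n$ large.

## 6. Proof of Theorem B

Since $A_0$ is simple and $h\ne0$, every positive element of $A_0$ is a limit of finite sums $\sum_j d_j^*hd_j$ with $d_j\in A_0$.

### Pure infiniteness

Suppose that $\varphi_v$ is not a trace. Then some centered $f\in A_v$ satisfies $\|f\Omega\|=1>\|f^*\Omega\|$. Using the letter $f$ many times, we obtain chains $g$ from $s$ to $s$ with $\|g\Omega\|=1$ and $\|g^*\Omega\|$ arbitrarily small.

Let $a,b\in A_0$ be positive, with $a\ne0$. By (5) and Proposition 3.1, there is $c\in A$ with $e_tc^*ac\,e_t\ge e_t$. Since $y_\mu\Omega\in e_tH$, we have $\psi(c^*ac)\ge1$. Rescale $c$ so that $\psi(c^*ac)=1$.

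Approximate $b$ by $\sum_j d_j^*hd_j$. Choose distinct strings $\kappa_j$ of equal length, and put
$$Y=\sum_jX_n(y_{\kappa_j}g)\,d_j .$$
Take $\|g^*\Omega\|$ small, $m$ large, and then $n$ large. By Lemma 5.2, $Y$ is close to $\sum_j T_n(y_{\kappa_j}g)d_j$, and $Y^*c^*acY$ is close to $\sum_jd_j^*hd_j$.

So $b$ is a limit of elements $x^*ax$. Using an approximate unit, we can take $x\in A_0$. Since $A_0$ is simple and infinite-dimensional, it is purely infinite. This proves (1).

A unital simple purely infinite algebra is selfless for every state [Oz, Theorem 3]. This proves (3) in the nontracial case.

### Uniqueness of the trace

From now on all $\varphi_v$ are traces. Then $\varphi$ is a trace, and $\psi(a)=\lim\varphi(ah_n)=\varphi(ah)$. For any tracial state $\tau$ on $A$, Lemma 5.1 gives
$$\tau(ah)=\lim_n\tau(\Phi'^{\,n}(a))=\tau(h')\,\varphi(ah)\qquad(a\in A).$$
So $\tau=\tau(h')\varphi$ on $\overline{\operatorname{span}}\,AhA=A_0$. Every tracial state on $A_0$ extends to one on $A$. Hence $A_0$ has a unique tracial state, which we now call $\tau$.

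### A creation operator in an ultrapower

Let $B=A_0$ if $A_0$ is unital, and $B=A_0+\mathbb C1$ otherwise. Then $\tau$ extends to a faithful tracial state on $B$. We claim that, for some ultrafilter $\mathcal U$, there are a positive contraction $k\in A_0^{\mathcal U}$ and an element $T\in B(H)^{\mathcal U}$ such that
$$ka=a\ \ (a\in A_0),\qquad kT=T,\qquad T^*bT=\tau(b)k\ \ (b\in B),\qquad S:=T+T^*\in A_0^{\mathcal U}.\tag{8}$$

Let $k_0\in A_0$ be a positive contraction, and approximate it by $\sum_i d_ihd_i^*$ with $d_i\in A_0$. Choose distinct strings $\kappa_i$ of equal length and put $g_{ij}=y_{\kappa_i}b_sy_{\kappa_j}^*$. Then $g_{ij}^*=g_{ji}$, and $\ell(g_{ij})^*\ell(g_{i'j'})=\delta_{ii'}\delta_{jj'}e_s$ by (3). Set
$$T_0=\sum_{i,j}d_i\,T_n(g_{ij})\,d_j^* .$$
By Lemma 5.2, $T_0+T_0^*$ is close to $\sum_{i,j} d_iX_n(g_{ij})d_j^*\in A_0$. For $a$ in any prescribed finite subset of $A$, the same lemma gives
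$$T_0^*aT_0\approx\sum_{i,j}\psi(d_i^*ad_i)\,d_jhd_j^*\approx\varphi(ak_0)\,k_0 .$$
All errors can be made arbitrarily small.

Include $1$ and $(1-k_0)^2$ in the finite subset, and let $k_0$ run through an approximate unit of $A_0$. Then $\varphi((1-k_0)^2k_0)\to0$, so $\|(1-k_0)T_0\|\to0$. Divide $T_0$ by $\|\varphi|_{A_0}\|^{1/2}$ and pass to a cofinal ultrafilter. This gives (8).

Let $F$ be the reduced free product of $(B,\tau)$ with $C[-2,2]$, the latter carrying the semicircle law. This law has no atoms, so $F$ is simple by the Corollary. By what we have just proved, $F$ has a unique tracial state.

We use the following consequence of the universal property of Toeplitz–Pimsner algebras; see [BO, Example 4.6.11] and [Oz].

**(T)** Suppose that a C\*-algebra contains a unital image of $B$ and an isometry $T$ with $T^*bT=\tau(b)1$ for all $b\in B$. Then the map on $B$ extends to a \*-homomorphism on $F$ that sends the semicircular generator to $T+T^*$.

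### The case where $A_0$ is unital

Here $k$ is the unit of $A_0$, and $T$ is an isometry in the corner cut by $k$. By (T), the diagonal embedding extends to a unital \*-homomorphism $F\to A_0^{\mathcal U}$. It is injective because $F$ is simple, and trace-preserving because $F$ has only one tracial state. So $(A_0,\tau)$ is selfless and has stable rank one. This completes the proof of (3).

Applying this conclusion to the simple free product $F$ itself shows that $F$ has stable rank one, whether or not $A_0$ is unital.

### Stable rank one in general

An extension of C\*-algebras of stable rank one has stable rank one if its index map $K_1\to K_0$ vanishes [LR]. Since $A/A_0$ is finite-dimensional, it remains to show that $B$ has stable rank one when $A_0$ is not unital.

We may assume that either $\operatorname{sp}(k)=[0,1]$ or $k$ is a projection. Indeed, suppose $\gamma\in(0,1)\setminus\operatorname{sp}(k)$. Let $f(x)=x^{-1/2}$ for $x>\gamma$ and $f(x)=0$ for $x<\gamma$. Since $f(k)T=T$, replacing $(k,T)$ by $(kf(k)^2,\,f(k)Tf(k))$ preserves (8).

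Put $B_1=C^*(B,k)$ and
$$E=C^*(B_1,S)\subseteq B^{\mathcal U},\qquad \mathcal E=C^*(B_1,T).$$
By (8), the element $k$ is central in $B_1$, and
$$T^*B_1T\subseteq\mathbb Ck,\qquad T^*B_1(1-k)=0,\qquad B_1(1-k)\subseteq C^*(1-k).$$
Here $C^*(1-k)$ is taken without adjoining a unit. So the closure of $\mathcal E(1-k)$ is spanned by the elements $b_0Tb_1\cdots Tb_p(1-k)$ with $b_i\in B_1$. This has two consequences.

First, each of these elements lies in $E(1-k)$. This follows by induction on $p$, after writing the leftmost $T$ as $S-T^*$. Hence $1-k$ generates the same ideal $\mathcal I$ in $E$ as in $\mathcal E$. Modulo $\mathcal I$, the element $T$ is an isometry. By (T), $E/\mathcal I$ is a quotient of $F$, so it has stable rank one.

Second, $(1-k)\mathcal E(1-k)\subseteq C^*(1-k)$. So $C^*(1-k)$ is a full hereditary subalgebra of $\mathcal I$. If $\operatorname{sp}(k)=[0,1]$, then $\mathcal I$ is Morita equivalent to $C_0(0,1]$. In that case $\mathcal I$ has stable rank one and $K_0(\mathcal I)=0$. If $k$ is a projection, then $T=kTk$, and $\mathcal I=\mathbb C(1-k)$ is a direct summand of $E$.

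In both cases $E$ has stable rank one. So every element of $B$ is a limit of invertible elements of $B^{\mathcal U}$, and therefore of invertible elements of $B$. This proves Theorem B. ∎

## 7. Proof of Theorem C

The case $|V|=2$ is [Ue, Theorem 4.1], so assume $|V|\ge3$. Apply the preceding sections with $A_v=M_v$, so that $M=A''$. Let $Mz$ be the weak closure of $A_0$, where $z$ is a central projection. By Theorem A, $M_d=M(1-z)$ is finite-dimensional. Put $M_c=Mz$, which is infinite-dimensional.

Let $\sigma$, $\Delta$ and $J$ be the modular group, operator and conjugation of the faithful normal state $\varphi$. By [CF], $\sigma$ restricts to $\sigma^{\varphi_v}$ on $M_v$. The conjugation $J$ reverses words and conjugates their letters, so $JM_vJ$ acts on the right end of a word.

### Choice of letters

For every $\delta>0$ we can choose $b_v$ with Arveson spectrum for $\sigma$ contained in $[-\delta,\delta]$. To see this, take a nonscalar $x\in M_v$ whose spectrum lies in an interval of length $\delta$. Then $x^*x$ and $xx^*$ have spectrum in $[-\delta,\delta]$. If one of them is nonscalar, center and normalize it.

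Otherwise $x$ is a multiple of a unitary, so $\|\Delta^{1/2}x\Omega\|=\|x^*\Omega\|=\|x\Omega\|$. This forces the interval to contain $0$, and we can use the real or the imaginary part of $x$.

The block length $d$ depends only on the walks chosen in the graph. We fix $\delta$ with
$$e^{\delta d}<\sqrt2\tag{9}$$
and use such letters. Then $y_\mu$ is entire analytic. The unit vector $y_\mu\Omega$ lies in the spectral subspace of $\log\Delta$ for the interval $[-\delta d|\mu|,\delta d|\mu|]$.

### Factoriality

By the KMS condition, $\varphi(\Phi^n(x))=\varphi(xk_n)$ for $x\in M$, where
$$k_n=2^{-n}\sum_{|\mu|=n}y_\mu^*\,\sigma_{-i}(y_\mu).$$
We have $e_ty_j^*\sigma_{-i}(y_j)e_t=\varphi(y_jy_j^*)e_t=e_t$. So $k_1-1$ maps $e_tH$ into $Q_tH\subseteq e_sH$. Also $\sigma_{-i}(y_\mu)\Omega\in e_tH$. By (3), the terms of the sum
$$(k_{n+1}-k_n)\Omega=2^{-n}\sum_{|\mu|=n}y_\mu^*(k_1-1)\,\sigma_{-i}(y_\mu)\Omega$$
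are orthogonal, and $\|(k_{n+1}-k_n)\Omega\|\le C2^{-n/2}e^{\delta dn}$.

By (9) this bound is summable. So $\varphi\circ\Phi^n$ converges in norm to a normal state on $M$, which extends $\psi'$. We also have
$$\|\Phi^n(x)\Omega\|^2\le C\,\varphi(\Phi^n(x^*x)).\tag{10}$$
Approximate $x\in M$ strongly by a bounded net in $A$. Lemma 5.1(c) and (10) then give
$$\Phi^n(x)\Omega\to\psi'(x)\,h\Omega\qquad(x\in M).\tag{11}$$

If $x$ is central, then $\Phi^n(x)=xh_n$, so $xh=\psi'(x)h$. The central support of $h$ is $z$, so $xz=\psi'(x)z$. Hence $M_c$ is a factor.

### Fullness

Let $(x_j)$ be a sequence of contractions in $M_c$ with $\varphi(x_j)=0$, such that $[x_j,a]\to0$ \*-strongly for all $a\in M$. We show that $\zeta_j=x_j\Omega$ tends to $0$ in norm. Applied also to the adjoints, this shows that every bounded central sequence is trivial, which implies fullness [Co].

Since $M_c$ is a factor, $x_j\to0$ weakly. After passing to a subsequence, $x_j^*x_j\to\gamma z$ weakly for some $\gamma\ge0$. We must show that $\gamma=0$.

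Fix $n\ge2$. Let $\mathbb E$ denote the average over pairs of strings $\mu,\nu$ of length $n$, and write $y=y_\mu y_\nu$. Define
$$\Lambda(\zeta)=\mathbb E\,\langle JyJ\zeta,\ y^*\zeta\rangle .$$

*Lower bound.* The element $x_j$ commutes with $JyJ$ and asymptotically commutes with $y$. Hence
$$\lim_j\Lambda(\zeta_j)=\gamma\,\mathbb E\langle Jy\Omega,\ y^*z\Omega\rangle.$$
We have $\langle Jy\Omega,y^*\Omega\rangle=\langle\Delta^{1/2}y\Omega,y\Omega\rangle\ge e^{-\delta dn}$. Since $(1-z)h=0$, we also have
$$\mathbb E\|y^*(1-z)\Omega\|^2=\varphi((1-z)h_{2n})\le\|h_{2n}-h\|\le C2^{-n}.$$
Therefore
$$\lim_j|\Lambda(\zeta_j)|\ge\gamma\,(e^{-\delta dn}-C2^{-n/2}).\tag{12}$$

*Upper bound.* Let $P_\nu$ be the range projection of $\ell(y_\nu^*)$. Let $\nu^-$ be $\nu$ with its first digit removed, so that $y_\nu^*=y_{\nu^-}^*y_{\nu_1}^*$. We claim that $(1-P_{\nu^-})JxJP_\nu$ has finite rank for every $x\in\mathcal A$.

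Apply the mirror image of (P2). All but finitely many basis words $\eta\in e_sH$ contain a letter that cannot be deleted by the right action $JxJ$. The block $y_{\nu_1}^*$ visits every vertex, so in the word $y_\nu^*\eta$ that letter is preceded by every letter of $y_{\nu^-}^*$. The prefix $y_{\nu^-}^*$ is therefore untouched, which proves the claim.

Taking adjoints, $P_\nu JyJ(1-P_{\nu^-})$ has finite rank. Since $\zeta_j\to0$ weakly, this operator sends $\zeta_j$ to $0$ in norm. By (2) we have $\|y\|\le Cn$, and by (3) we have $\sum_\nu P_{\nu^-}\le2$. Thus
$$\limsup_j\mathbb E\|P_\nu JyJ\zeta_j\|^2\le Cn^2\limsup_j\mathbb E\|P_{\nu^-}\zeta_j\|^2\le Cn^22^{-n}.$$
On the other hand, $(1-P_\nu)y_\nu^*e_s=0$. So Lemma 5.1 gives
$$\mathbb E\|(1-P_\nu)y^*\zeta_j\|^2\le\mathbb E\|y_\nu^*Q_sy_\mu^*\zeta_j\|^2\le\|h_n\|\,\|\Phi^n(Q_s)\|\le C2^{-n}.$$
The same lemma bounds $\mathbb E\|y^*\zeta_j\|^2$ and $\mathbb E\|JyJ\zeta_j\|^2$ by $C$. Insert $1=P_\nu+(1-P_\nu)$ in the definition of $\Lambda$ and use Cauchy–Schwarz. This gives
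$$\limsup_j|\Lambda(\zeta_j)|\le Cn2^{-n/2}.\tag{13}$$

By (9), the bounds (12) and (13) are incompatible for large $n$ unless $\gamma=0$. So $M_c$ is full.

### The invariant $T(M_c)$

If $\sigma_r^{\varphi_v}=\mathrm{id}$ for all $v$, then $\sigma_r=\mathrm{id}$, so $r\in T(M_c)$.

Conversely, let $\theta=\sigma_r$ be inner on $M_c$. Then there is a unitary $u$ of $M_c$ with $\theta(x)u=ux$ for all $x\in M$. Fix any vertex $t$ and a vertex $s$ free from it. Choose blocks from $s$ to $t$ as above, with the extra requirement $\delta|r|<1$. We will show that $\theta$ is the identity on $M_t$.

*Step 1: $\theta$ fixes every letter $b_v$.* Put $\kappa=|\langle\theta(b_v)\Omega,b_v\Omega\rangle|$. If $\kappa=1$, then $\theta(b_v)=\pm b_v$, and the condition $\delta|r|<1$ excludes the minus sign. Suppose for a contradiction that $\kappa<1$.

Define $\Phi_\theta(x)=\frac12\sum_i\theta(y_i)xy_i^*$. The elements $\theta(y_i)$ also form a pair of blocks. By Cauchy–Schwarz, the maps $\Phi_\theta^n$ are uniformly bounded, and
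$$\|\Phi_\theta^n(x-e_sxe_s)\|\le C2^{-n/2}\|x\|,\qquad \|\Phi_\theta^n(x)\Omega\|^2\le C\,\varphi(\Phi^n(x^*x))\qquad(x\in M).\tag{14}$$

Let $a$ have degree at most $m$, and let $|\mu|=N>2m$. Number the letters at $v$ in each word from the left. In the range of $\ell(y_\mu^*)$, the first $N$ of them equal $b_v$. Each generator can create, change or delete only the first of these letters. So in the range of $a\,\ell(y_\mu^*)$, the letters at $v$ numbered $m+1,\dots,N-m$ still equal $b_v$. In the range of $\ell(\theta(y_\mu^*))$, they equal $\theta(b_v)$. Hence
$$\|\ell(\theta(y_\mu^*))^*\,a\,\ell(y_\mu^*)\|\le\kappa^{N-2m}\|a\|.$$

It follows that $e_s\Phi_\theta^N(a)e_s\to0$. By the first estimate in (14), $\Phi_\theta^n(a)\to0$. By the second estimate and the approximation used for (11), $\Phi_\theta^n(x)\Omega\to0$ for all $x\in M$. But $\Phi_\theta^n(u)=uh_n\to uh\ne0$, a contradiction.

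*Step 2.* By Step 1, $u$ commutes with the blocks and hence with $h$. So (11) gives $uh=hu=\psi'(u)h$, and $\psi'(u)\ne0$.

Let $a\in M_t$ and $g=\theta(a)-a$, which is a centered element of $M_t$. Multiplying $\theta(a)u=ua$ by $h$ on both sides gives $hgh=0$.

Since $e_she_s=e_s$, we have $h\Omega\in\Omega+Q_sH\subseteq e_tH$. So $gh\Omega=\ell(g)h\Omega$ lies in $Q_tH\subseteq e_sH$ and has norm $\|g\Omega\|\,\|h\Omega\|$. Using $e_she_s=e_s$ again, we get $gh\Omega=e_shgh\Omega=0$. Hence $g=0$.

This proves the formula for $T(M_c)$.

### The type

If all $\varphi_v$ are traces, then $M_c$ is a finite infinite-dimensional factor, so it is of type $\mathrm{II}_1$. Otherwise $T(M_c)\ne\mathbb R$, so $M_c$ is of type III. A full factor with separable predual is not of type $\mathrm{III}_0$ [Co]. Finally, $T=\frac{2\pi}{\log\lambda}\mathbb Z$ for a factor of type $\mathrm{III}_\lambda$ with $0<\lambda<1$, and $T=\{0\}$ for a factor of type $\mathrm{III}_1$. This proves Theorem C. ∎
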